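\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathbb W}
\newcommand{\T}{\mathbb T}
\newcommand{\rr}{\mathfrak r}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cl}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\Tcl}{T^{\mathrm{cl}}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
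\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\EN}{EN}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}

\title{Modular symbols and several variable $p$-adic $L$-functions at
all cuspidal classical points of the Hilbert eigenvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fix a totally real field $F$ of degree $d$ with ring of integers $\rr$,
an arbitrary prime $p$, and an ideal $\n$ prime to $p$. Identify $\C$
with $\overline\Q_p$, and let $L/\Q_p$ be a sufficiently large finite
extension. The set $I$ of embeddings $F\to L$ is partitioned into
subsets $I_v$, for $v\mid p$, of cardinality $d_v=[F_v:\Q_p]$. Let
$\Gamma$ be the Galois group of the maximal abelian extension of $F$
unramified outside $p\infty$, and $\cl X(\Gamma)$ its rigid space of
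characters.

For odd $p$ unramified in $F$, Balasubramanyam and Longo \cite{BL}
attach a $p$-adic $L$-function in several variables to a nearly ordinary
Hida family. Their construction rests on a control theorem: the modular
symbol of a primitive form extends, essentially uniquely, to an
eigensymbol over the family. The nearly ordinary case was developed
further by Ochiai \cite{Oc} and Dimitrov \cite{Di}, and regular
non-critical refinements were treated by Barrera, Dimitrov and Jorza
\cite{BDJ}. Critical refinements were reached by Bergdall and Hansen
\cite{BH}, who extend Bella\"iche's work \cite{Be} over $\Q$. They
require the refined form to be \emph{decent}. This means that it is
non-critical, or else that
\begin{itemize}
\item[(a)] its overconvergent cohomology is concentrated in degree $d$,
\item[(b)] its adjoint Bloch--Kato Selmer group vanishes, and
\item[(c)] its Hecke polynomials at the places above $p$ have distinct
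roots.
\end{itemize}
Towards (a) there are the vanishing theorems of Caraiani and Tamiozzo
\cite{CT}, for non-solvable residual image, and of Jiang and Pan
\cite{JP}, for forms without complex multiplication. Newton and Thorne
\cite{NT} prove (b) unless the form has complex multiplication by a
subfield of $F(\mu_{p^\infty})$. Condition (c), on the other hand, fails
for some very natural forms. Double roots have been studied over $\Q$,
where they conjecturally never occur, by Betina and Williams \cite{BW}
and by Molina Blanco \cite{Mo}.

In this paper we prove a control theorem and construct the several
variable $p$-adic $L$-function with none of these hypotheses. When (c)
fails, the correct statements take a new shape.

An \emph{arithmetic point} is a pair $x=(\pi,\alpha)$. Here $\pi$ is a
cohomological cuspidal representation of $\GL_2(\mathbb A_F)$ whose
conductor away from $p$ is $\n$, with Galois representation $\rho_x$, and
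$\alpha=(\alpha_v)_{v\mid p}$, where $\alpha_v$ is a character which
embeds in the Weil--Deligne representation of $\rho_x|G_{F_v}$. Such an
$\alpha$ exists as soon as no $\pi_v$ with $v\mid p$ is supercuspidal.
Let $N_v$ be the space of maps from $\alpha_v$ to that Weil--Deligne
representation, and $m_v\in\{1,2\}$ its dimension. We call $v$
\emph{scalar} if $m_v=2$. For $\sigma\in I_v$, reduction modulo the line
of the Hodge filtration at $\sigma$ gives a linear form
\[\xi_\sigma:N_v\longrightarrow L,\]
well defined up to a non-zero factor. A \emph{triangulation} of $x$ is a
tuple $\ell=(\ell_v)$ of non-zero vectors $\ell_v\in N_v$, taken up to
scalars. We put $\xi(\ell)=\prod_v\prod_{\sigma\in I_v}\xi_\sigma(\ell_v)$.
Thus $\xi(\ell)\ne0$ exactly when $\ell$ is non-critical in the sense of
$p$-adic Hodge theory.

Let $\lambda$ be the weight of $x$ and $D_\lambda$ the corresponding
module of distributions on the Hilbert modular variety $Y$. For a sign
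$\eps\in\{\pm1\}^I$, let $\Psi_x^\eps$ be the classical modular symbol
of $x$ divided by a Shimura period, and let $\spe$ denote the
specialization from overconvergent to classical symbols. Let $T$ be the
completed local ring of the eigenvariety at $x$, and $M^\eps$ the
$T$-module of families of modular symbols of sign $\eps$. Precise
definitions are in \S\ref{sec2}.

\begin{theorem}\label{thA}
Let $x$ be any arithmetic point and $\eps$ any sign.
\begin{enumerate}
\item We have $H^i_c(Y,D_\lambda)_x=0$ for $i\ne d$, and $M^\eps$ is
free of rank one over $T$.
\item The eigenspace of $x$ is given, canonically up to a scalar, by
\[H^d_c(Y,D_\lambda)^\eps[x]\simeq\bigotimes_{v\mid p}\Sym^{d_v}N_v.\]
Its dimension is therefore $\prod_{v\ \mathrm{scalar}}(1+d_v)$.
\item Let $\Phi_\ell$ be the eigensymbol corresponding to
$\bigotimes_v\ell_v^{d_v}$. There is $c\in L^\times$ such that
$\spe(\Phi_\ell)=c\,\xi(\ell)\,\Psi_x^\eps$ for every $\ell$.
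\end{enumerate}
\end{theorem}

So eigensymbols are attached to triangulations, and the same is true of
$p$-adic $L$-functions. In the next statement $L(\Psi,\chi)$ is the
special value of a classical symbol at a critical character $\chi$. For
$\Psi=\Psi_x^\eps$ it is the algebraic part of a critical value of the
complex $L$-function times the usual factor at $p$; see
\S\ref{sec-classical}.

\begin{theorem}\label{thB}
Let $x$ be any arithmetic point and $\eps$ any sign. There are an
affinoid neighbourhood $V$ of $x$ in the eigenvariety, a projective
morphism $\widetilde V\to V$ whose fibre over each arithmetic point is its
set of triangulations, a line bundle $\cl L$ on $\widetilde V$, and a
section
\[L_p^\eps\in H^0\big(\widetilde V\times\cl X(\Gamma),\cl L\big),\]
canonical up to $\cl O(V)^\times$, with the following property. For every
arithmetic point $x'\in V$ there is a period $\Omega(x')\ne0$ such that
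\[L_p^\eps(x',\ell,\chi)=\Omega(x')\,\xi(\ell)\,L(\Psi_{x'}^\eps,\chi)\]
for all triangulations $\ell$ of $x'$ and all critical characters $\chi$
of sign $\eps$. Here the vectors $\ell_v$ are used to trivialize the
fibre of $\cl L$. If $x$ has no scalar place, then $\widetilde V=V$ and
$\cl L$ is trivial.
\end{theorem}

\begin{coro}\label{corC}
If no $\pi_v$ with $v\mid p$ is a principal series with two equal
characters, the eigenvariety is smooth at $x$. In general it is
Cohen--Macaulay at $x$, and it is Gorenstein there if and only if $x$ has
no scalar place.
\end{coro}

For example, take an elliptic curve over $\Q$ with good reduction at $p$
and $a_p=0$, and a real quadratic field $F$ in which $p$ is inert. The
square of crystalline Frobenius is $-p$, so $p$ is a scalar place for the
base change. For each sign the eigensymbols form a space of dimension
three. Thus the multiplicity one theorem of \cite{BH} is false without
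(c). Remark \ref{rem-necessary} shows that $\widetilde V$ cannot be
replaced by $V$ in the construction.

The proofs use several earlier ideas. The map from overconvergent forms
to cohomology in \S\ref{sec-lift} is a version for Hilbert modular
varieties of Howe's cup product \cite{Ho}; see also \cite{Pa}. Partial
Frobenii are used as in \cite{Ne,TX}. The argument of \S\ref{sec-signs}
is parallel to one of Jiang and Pan \cite{JP}, who use partial Sen
operators instead. Proposition \ref{prop-kernel} is a scheme-theoretic,
finite slope form of the principle that de Rham eigenclasses are
classical, for which see \cite{Ji}. At regular points our equations for
$T$ are the ones suggested by the local model of \cite{BHS}. Failures of
freeness or multiplicity one on other eigenvarieties were found in
\cite{HHS} for $U(3)$ and in \cite{BMP} in weight one.

When $\xi(\ell)=0$, the function $L_p^\eps(x,\ell,\cdot)$ comes from a
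non-zero eigensymbol but vanishes at all critical characters. As in
\cite{BH}, we do not prove that this function is non-zero.

\section{Overconvergent modular symbols}\label{sec2}

\subsection{Distributions and Hecke operators}

We follow the conventions of \cite{BH}, where the foundations recalled
here can be found. A \emph{weight} is a pair $\kappa=(\kappa_1,\kappa_2)$
of continuous characters of $\rr_p^\times$, with values in an affinoid
algebra, such that $\kappa_1\kappa_2$ kills a subgroup of finite index of
$\rr^\times$. Near $1$ we have
$(\kappa_1/\kappa_2)(u)=\prod u_\sigma^{n_\sigma(\kappa)}$, where
$u_\sigma=\sigma(u)$. Choose uniformizers $\varpi_v$ and extend
$\kappa_2$ to $F_p^\times$ by $\kappa_2(\varpi_v)=1$. Let $A_\kappa$ be
the space of locally analytic functions on $\rr_p$, with the action
\[(\phi|\gamma)(u)=j_\kappa(\gamma,u)\phi(\gamma u),\qquad
j_\kappa(\gamma,u)=(\kappa_1/\kappa_2)(\mathsf cu+\mathsf d)\,
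\kappa_2(\det\gamma).\]
Here $\gamma=\left(\begin{smallmatrix}\mathsf a&\mathsf b\\ \mathsf
c&\mathsf d\end{smallmatrix}\right)\in\GL_2(F_p)$ has integral entries,
$\mathsf d$ is a unit, and $\mathsf c$ is divisible by each $v\mid p$.
Let $D_\kappa$ be the continuous dual of $A_\kappa$.

Let $Y$ be the Hilbert modular variety of tame level $U_1(\n)$ and
Iwahori level at $p$. Its cohomology in characteristic zero is computed
by passing to a small normal subgroup of the tame level and taking
invariants, so we may assume the level neat in geometric arguments. The
Hecke algebra $\cl H$ is generated by $T_v,S_v$ for $v\nmid\n p$ and by
$U_v$ for $v\mid\n p$. We only consider the part of the cohomology of
finite slope for $U_p=\prod_{v\mid p}U_v$. This part is unchanged if the
level at $p$ is replaced by $U_0(p^r)$, or $A_\kappa$ by the Banach space
of functions with a fixed radius of analyticity.

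Let $J\subseteq I$, and suppose that $n_\sigma=n_\sigma(\kappa)$ is an
integer $\ge0$ for $\sigma\in J$. Put $h_\sigma=n_\sigma+1$. Let
$A^J_\kappa$ consist of the functions killed by
$(\partial/\partial u_\sigma)^{h_\sigma}$ for all $\sigma\in J$, and let
$D^J_\kappa$ be its dual. If $\sigma\notin J$ and $n_\sigma$ is also an
integer $\geq0$, Bol's identity gives an exact sequence
\begin{equation}\label{bol}
0\to D^J_{s_\sigma\kappa}\to D^J_\kappa\to D_\kappa^{J\cup\{\sigma\}}\to0,
\qquad s_\sigma\kappa=(\kappa_1\sigma^{-h_\sigma},\kappa_2\sigma^{h_\sigma}).
\end{equation}
It is Hecke equivariant once $U_v$, for $\sigma\in I_v$, is multiplied by
$\sigma(\varpi_v)^{h_\sigma}$ on the first term. The specialization
$\spe$ is induced by $D_\kappa\to D^I_\kappa$.

From now on fix an arithmetic point $x=(\pi,\alpha)$. By local--global
compatibility \cite{Sk} it determines a locally algebraic weight
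$\lambda$, with all $n_\sigma\ge0$, and a system of eigenvalues of
$\cl H$ of finite slope. Unless another weight is indicated, $n_\sigma$
and $h_\sigma$ refer to $\lambda$. Put $a_v=U_v-U_v(x)$ for $v\mid p$.
Put $e_v=2$ if $\pi_v$ is a principal series with two equal characters,
and $e_v=1$ otherwise. When $e_v=2$ the Jacquet module of $\pi_v$ is a
non-split self-extension of a character. Hence the
Eichler--Shimura--Harder isomorphism and the theory of newforms give
\begin{equation}\label{classical}
H^d_c(Y,D^I_\lambda)_x^\eps\simeq\Tcl:=L[a_v:v\mid p]/(a_v^{e_v}:v\mid p).
\end{equation}
The socle of this module is spanned by $\Psi_x^\eps$.

For $J\subseteq I$, the \emph{companion} $x_J$ is the system of
eigenvalues in weight $s_J\lambda=(\prod_{\sigma\in J}s_\sigma)\lambda$
obtained from $x$ by dividing each $U_v(x)$, $v\mid p$, by
$\prod_{\sigma\in J\cap I_v}\sigma(\varpi_v)^{h_\sigma}$. It need not
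occur in the cohomology. Note that $x_\emptyset=x$.

\subsection{Cohomology outside the middle degree}\label{sec-van}

Let $q$ be a rational prime, totally split in $F$ and prime to $p$ and to
the level. The tower of Hilbert modular varieties of $p$-power level has
good reduction at $q$, with smooth toroidal compactifications. Its
cohomology may therefore be computed over $\overline{\mathbb F}_q$.

For $v\mid q$, the partial Frobenius $\varphi_v$ divides an abelian
variety by the $v$-part of the kernel of Frobenius. The $\varphi_v$
commute with each other and with the Hecke operators prime to $q$, and
their product is Frobenius. With the usual normalization of the canonical
model, $S_v$ is division by the $v$-torsion, and on cohomology we have
the congruence relation
\begin{equation}\label{congruence}
\varphi_v^2-T_v\varphi_v+qS_v=0.
\end{equation}
See \cite[Appendix]{Ne} and \cite[\S4]{TX}.

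\begin{proposition}\label{prop-van}
Let $\kappa$ be an $L$-valued weight for which $D^J_\kappa$ is defined.
After localization at the spherical eigenvalues of $\pi$, the finite
slope parts of $H^i_c(Y,D^J_\kappa)$ and $H^i(Y,D^J_\kappa)$ coincide,
and they vanish for $i\ne d$.
\end{proposition}

\begin{proof}
First let $E$ be the local system attached to a finite $p$-primary module
over the level group at $p$. We claim that
\[\Delta=\prod_{v\mid q}\big(T_v^2-(q+1)^2S_v\big)\]
kills $H^i(Y,E)$ for $i<d$.

Work over $\overline{\mathbb F}_q$. Let $j:Y\to Y^*$ be the minimal
compactification, $Z_v\subset Y$ the locus where the $v$-divisible group
is supersingular, and $Z=\bigcup Z_v$. Then $Z$ is the zero locus of the
Hasse invariant on $Y^*$, so $Y^*\setminus Z$ is affine. The group
$H^i_c(Y^*\setminus Z,Rj_*E)$ is dual to
$H^{2d-i}(Y^*\setminus Z,j_!E^\vee)$, which vanishes for $i<d$ by Artin's
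theorem. Hence $H^i(Y,E)$ injects into $H^i(Z,E)$.

On $Z_v$, the $v$-part of the kernel of the square of Frobenius is the
$v$-torsion, so $\varphi_v^2=S_v$ there. Filtering $Z$ by unions of the
$Z_v$ shows that $\prod_v(\varphi_v^2-S_v)$ kills $H^i(Z,E)$, and hence
$H^i(Y,E)$. The claim follows, because by \eqref{congruence}
\[\varphi_v^2\big(T_v^2-(q+1)^2S_v\big)=(\varphi_v^2-S_v)(\varphi_v^2-q^2S_v).\]

By Poincar\'e duality, $\Delta$ kills $H^i_c(Y,E)$ for $i>d$. The unit
ball $D^\circ$ of a Banach model of $D^J_\kappa$ is an inverse limit of
modules $E$, so both statements hold for $D^\circ$. Since $\pi_v$ is
generic for $v\mid q$, the eigenvalue of $\Delta$ on $\pi$ is non-zero.

It remains to show that $\pi$ does not occur in the finite slope
cohomology of the Borel--Serre boundary $\partial Y$. Given $E$, let
$v=(b)$ be a prime with $b$ totally positive and congruent to $1$ modulo
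a sufficiently divisible integer. On the cohomology of a cusp stabilizer,
$T_v$ is the sum of pullback and transfer along conjugation by
$\mathrm{diag}(b,1)$, which is an injective endomorphism of index $Nv$.
The stabilizer is polycyclic, so its cohomology with coefficients in $E$
is inflated from a finite quotient. The congruence on $b$ thus makes the
pullback the identity, and then the transfer is $Nv$. So $T_v=1+Nv$ on
$H^*(\partial Y,E)$.

Now take $g$ in the commutator subgroup of $G_F$, and primes $v_k$ whose
Frobenius elements approximate $g$ in larger and larger finite quotients.
By the above, $T_{v_k}-2$ tends to zero on the profinite group
$H^*(\partial Y,D^\circ)$. A non-zero eigenclass of finite slope pairs
non-trivially with some cycle with coefficients in the Banach model of
$A^J_\kappa$, and this pairing is continuous for the profinite topology.
If the eigenvalues were those of $\pi$, we would get
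$\mathrm{tr}\,\rho_x(g)=2$. The commutator subgroup would then act
unipotently, contrary to the irreducibility of $\rho_x$.
\end{proof}

\subsection{Families}\label{sec-families}

We fix the central character, since the remaining directions of weight
space come from twists by characters of $\Gamma$. So let $U$ be a small
closed polydisc around $\lambda$ in the $d$-dimensional space of weights
$(\lambda_1\nu,\lambda_2\nu^{-1})$. It has coordinates
$w_\sigma=n_\sigma(\kappa)-n_\sigma$, and we put
$\Lambda=L[\![w_\sigma:\sigma\in I]\!]$. Translation identifies $U$ with
a polydisc around each $s_J\lambda$.

Cohomology of bounded slope is computed by a perfect complex over
$\cl O(U)$ which commutes with base change. By Proposition
\ref{prop-van}, after shrinking $U$ there is a Hecke stable summand
$\W=\bigoplus_\eps\W^\eps$ of $H^d_c(Y,D_U)$ which is finite free over
$\cl O(U)$, commutes with specialization, and has fibre
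$H^d_c(Y,D_\lambda)_x$ at $\lambda$. Let $\T$ be the $\cl O(U)$-algebra
generated by $\cl H$ on $\W$. Then $V=\Sp\T$ is a neighbourhood of $x$ in
the eigenvariety. We shrink $U$ freely.

\begin{lemma}\label{lem-families}
The algebra $\T$ is reduced and its arithmetic points are Zariski dense.
The modules $\W^\eps$ are faithful and have the same $\cl O(U)$-rank.
There is a representation $\rho:G_F\to\GL_2(\T)$ interpolating those of
the arithmetic points.

The same holds for each companion $x_J$ which occurs in the cohomology.
It also holds for the coefficients $D^{\{\sigma\}}$ over
$U\cap\{w_\sigma=0\}$, if $\sigma\in I_v$ and $d_v>1$.
\end{lemma}

\begin{proof}
This is the usual argument. The locally algebraic weights with all
$n_\sigma(\kappa)$ large are Zariski dense in $U$. At such a weight the
fibre of $\W$ is classical by \eqref{bol}, because its slopes are
bounded. It is cuspidal because the boundary does not contribute. For the
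same reason of slopes, all its points have $e_v=1$.

The traces of the Galois representations at these points interpolate.
Since $\rho_x$ is absolutely irreducible, we obtain $\rho$ over
$\T^{\mathrm{red}}$. Away from $p$ the inertial type is locally constant
and non-vanishing of monodromy is an open condition. So the tame
conductor cannot drop near $x$, and the classical points are new of level
$\n$. Their fibres are therefore semisimple, with each system of
eigenvalues occurring once in each sign. The assertions follow by
density.

The proof for companions is identical. In the last case take
$n_\tau(\kappa)$ large for all $\tau\ne\sigma$, and note that every place
above $p$ has such an embedding $\tau$.
\end{proof}

Let $T$ and $M=\bigoplus M^\eps$ be the completions of $\T$ and $\W$ at
$x$, and let $\m$ be the maximal ideal of $T$. More generally, for
disjoint $J,J'\subseteq I$, let $M^J_{J'}$ be the module obtained in the
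same way from the point $x_{J'}$ and the coefficients $D^J$. It is finite
free over $\Lambda/(w_\sigma:\sigma\in J)$, possibly zero. We omit empty
indices and braces. For $\sigma\notin J\cup J'$, the sequence \eqref{bol}
and Proposition \ref{prop-van} give an exact sequence
\begin{equation}\label{bgg}
0\to M^J_{J'\cup\sigma}/w_\sigma\to M^J_{J'}/w_\sigma\to
M^{J\cup\sigma}_{J'}\to0.
\end{equation}
The module $M^I$ is the space of classical symbols described by
\eqref{classical}.

\subsection{Crystalline periods}

Fix $v\mid p$. Define $\delta_v:F_v^\times\to\T^\times$ by
$\delta_v(\varpi_v)=U_v$ and by $\delta_v=\kappa_2^{-1}$ on units.
Consider the $(\varphi,\Gamma)$-module
\[\cl D=D_{\mathrm{rig}}(\rho|G_{F_v})(\delta_v^{-1}).\]
Its Sen operator at $\sigma\in I_v$ has eigenvalues $0$ and
$-h_\sigma-w_\sigma$. The fibre $\cl D_x$ is de Rham, with filtration
jumping at $0$ and $h_\sigma$, and $H^0(\cl D_x)=N_v$. Let $t_\sigma$ be
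the factor of Fontaine's element $t$ attached to $\sigma$. Inside $N_v$
we have $H^0(t_\sigma^{h_\sigma}\cl D_x)=\ker\xi_\sigma$.

By \cite{KPX}, the complex $R\Gamma(\cl D)$ is perfect and commutes with
base change, and Tate duality and the Euler characteristic formula hold.
In particular there is a finite $\T$-module $\cl Q_v$ such that
\[\Hom_\T(\cl Q_v,R)=H^0(\cl D\otimes_\T R)\]
for affinoid $\T$-algebras $R$. Its support contains the arithmetic
points, so it is all of $V$. Put $Q_v=\cl Q_v\otimes_\T T$. Then
$Q_v/\m Q_v=N_v^\vee$.

\begin{lemma}\label{lem-matrix}
The module $Q_v$ is the cokernel of an $m_v\times(d_v+m_v)$ matrix over
$T$ of the form
\[\Theta_v=\big((c_\sigma)_{\sigma\in I_v}\ \big|\ B_v\big),\qquad
c_\sigma=y_\sigma\xi_\sigma-w_\sigma\eta_\sigma .\]
Here $y_\sigma\in\m$, the square matrix $B_v$ has entries in $\m$, the
two vectors $\xi_\sigma,\eta_\sigma$ generate $T^{m_v}$, and $\xi_\sigma$
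lifts the linear form of the same name. Moreover:
\begin{enumerate}
\item The maximal minors of $\Theta_v$ are zero.
\item The image of $y_\sigma$ in $\Tcl$ is zero. If $v$ is scalar, the
image of $B_v$ is $a_v$ times an invertible matrix.
\item If $d_v>1$, then $y_\sigma$ kills $M^\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\pi_v$ is generic, its Weil--Deligne representation has no
non-zero map to its Tate twist. As $\alpha_v$ is a subrepresentation, it
follows that $H^0(\cl D_x^\vee(1)[1/t])=0$. By duality, $H^2$ vanishes
for $\cl D_x$ and for $(\prod_\sigma t_\sigma^{h_\sigma+1})\cl D_x$. So
the minimal complex representing $R\Gamma(\cl D)\otimes T$ is
$[T^{m_v}\to T^{m_v+2d_v}]$.

Over Artinian quotients of $T$, the cohomology of
$\cl D/t_\sigma^{h_\sigma+1}$ is that of the cyclotomic group acting on
$D^+_{\mathrm{dif},\sigma}(\cl D)/t^{h_\sigma+1}$ (see \cite{Li,KPX}).
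Only two Sen eigenvalues of this module lie in $\m$. They are $0$, on the
quotient modulo $t$, and $-w_\sigma$, on the submodule divisible by
$t^{h_\sigma}$. Passing to the limit, the cohomology over $T$ is computed
by a complex
\[\nabla_\sigma:Tf_0\oplus Tf_1\to Tf_0\oplus Tf_1,\qquad
\nabla_\sigma f_0=y_\sigma f_1,\quad\nabla_\sigma f_1=-w_\sigma f_1.\]
We have $y_\sigma\in\m$ because $\cl D_x$ is de Rham.

The map $\cl D\to\bigoplus_\sigma\cl D/t_\sigma^{h_\sigma+1}$ induces a
map of minimal complexes. In degree $0$ each component
$(\xi_\sigma,\eta_\sigma):T^{m_v}\to Tf_0\oplus Tf_1$ is a split
injection, since $N_v$ injects into $D_{\mathrm{dR},\sigma}(\cl D_x)$. In
degree $1$ the map is surjective, by the vanishing of $H^2$ above. In a
suitable basis of $T^{m_v+2d_v}$, the components of the differential are
therefore the $d_v$ forms $c_\sigma$, then $d_v$ zeros, and $m_v$ further
forms, which we take as the columns of $B_v$. Transposing gives the
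presentation.

Part 1 holds because $T$ is reduced and $Q_v$ has full support.

Over $\Tcl$ the traces of $\rho$ are constant, so $\rho$ is constant and
$\cl D$ is an unramified twist of $\cl D_x$. This gives $y_\sigma=0$, and
so $c_\sigma=0$. Let $v$ be scalar, so that $e_v=2$. The twist is defined
over $L[a_v]/(a_v^2)$, where its $H^0$ is $a_vN_v$. Hence the
differential is $a_v$ times a matrix which is injective modulo $\m$. The
rows of this matrix belonging to the $c_\sigma$ and to the zeros are
killed by $a_v\neq0$, so they vanish modulo $\m$. The remaining block is
thus invertible, which proves part 2.

At an arithmetic point with $w_\sigma=0$, the space
$H^0(\cl D/t_\sigma^{h_\sigma+1})$ has dimension $2$. By Lemma
\ref{lem-families}, such points are dense for the Hecke algebra with
coefficients $D^\sigma$, and this algebra is reduced. So $\nabla_\sigma$
vanishes over its completion, which proves part 3.
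\end{proof}

\begin{lemma}\label{lem-companion}
\begin{enumerate}
\item If $M_J\ne0$, the forms $\xi_\sigma$ with $\sigma\in J\cap I_v$
have a common non-trivial zero in $N_v$.
\item Let $\sigma\in I_v$ with $M_\sigma\ne0$, and let $R$ be the image
of $T$ in $\End(M_\sigma/w_\sigma)$. There is a surjection $Q_v\to R$
which kills $\xi_\sigma$.
\item If $v$ is scalar and $\sigma\in I_v$, there is $\tau\in I_v$ such
that $\xi_\sigma,\xi_\tau$ is a basis of $T^2$. In particular $d_v>1$ and
$M_{\{\sigma,\tau\}}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form the analogues $\cl D'$ and $Q'_v$ of $\cl D$ and $Q_v$ over the
Hecke algebra $T'$ of $x_J$. The fibre of $\cl D'$ is
$(\prod_{\sigma\in J\cap I_v}t_\sigma^{h_\sigma})\cl D_x$, and $Q_v'$ has
full support. This gives part 1.

For $J=\{\sigma\}$, the fibre of $Q'_v$ is dual to $\ker\xi_\sigma$,
which has dimension at most one. As $T'$ is reduced, $Q'_v\simeq T'$. By
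\eqref{bgg}, $R$ is a common quotient of $T$ and $T'$. Over $R$ the two
Galois representations have the same traces, so they are isomorphic, and
$\cl D'=t_\sigma^{h_\sigma}\cl D$. A generator of $\Hom(Q_v',T')$ thus
gives compatible classes in $H^0(t_\sigma^{h_\sigma}\cl D)$ over the
Artinian quotients of $R$, which are non-zero modulo $\m$. Their image in
$\Hom(Q_v,R)$ is surjective. It kills $\xi_\sigma$, because $\xi_\sigma$
computes reduction modulo $t_\sigma$. This proves part 2.

Let $v$ be scalar. Then every line of $N_v$ defines a subobject of
$D_{\mathrm{pst}}(\rho_x|G_{F_v})$ with half of the total Newton number.
By weak admissibility, no such line is the Hodge line at all the
embeddings in $I_v$. This gives $\tau$, and part 1 gives the last
assertion.
\end{proof}

\section{The Control Theorem}

\subsection{Statement}

\begin{theorem}\label{control}
For every arithmetic point $x$ and every sign $\eps$:
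\begin{enumerate}
\item The module $M^\eps$ is free of rank one over $T$.
\item There is an isomorphism of $T$-modules, unique up to $T^\times$,
\[\Hom_\Lambda(M^\eps,\Lambda)\simeq\bigotimes_{v\mid p}\Sym^{d_v}Q_v.\]
\item Modulo $\m$, the left side is the dual of
$H^d_c(Y,D_\lambda)^\eps[x]$. The linear form
$\Phi\mapsto\spe(\Phi)/\Psi_x^\eps$ corresponds to a non-zero constant
times $\bigotimes_v\prod_{\sigma\in I_v}\xi_\sigma$.
\item The ring $T$ is the quotient of the power series ring
$S=L[\![w_\sigma,y_\sigma,a_v]\!]$ by the maximal minors of suitable
lifts of the matrices $\Theta_v$.
\end{enumerate}
\end{theorem}

The proof is given in \S\ref{sec-proof}, once the kernel of the
specialization map has been found in \S\ref{sec-kernel}. The results of
\S\ref{sec-lift} and \S\ref{sec-signs} are needed only when $x$ has a
scalar place, so in those two subsections we assume $d>1$.

\subsection{Lifting overconvergent cusp forms}\label{sec-lift}

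\begin{proposition}\label{prop-onesign}
For each $J\subseteq I$ there is a sign $\eps$ such that $M_J^\eps$ is
cyclic over its Hecke algebra.
\end{proposition}

We may assume $M_J\neq0$. Put $\kappa=s_J\lambda$, and note that
$n_\sigma(\kappa)\ne-1$ for all $\sigma$. Take the level $U_0(p^r)$ at
$p$, with $r$ so large that $j_\kappa(\gamma,u)$ converges on the
polydisc $|u_\sigma|\le p$. Let $A=\C_p\langle u_\sigma:\sigma\in
I\rangle$. Give $H^d(Y,A)$ the transposed Hecke operators, and let
$H=\bigoplus H^\eps$ be its generalized eigenspace for $x_J$. By
Poincar\'e duality, $H$ is dual to $(M_J/\m_\Lambda)\otimes\C_p$. So we
must find a sign for which $H^\eps$ has a socle of dimension one.

Let $X$ be a smooth toroidal compactification of $Y$ over $\C_p$, with
its pro-Kummer-\'etale site, and let $X_\infty\to X$ be the tower of
infinite level at $p$. We use the following known results.

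\begin{itemize}
\item[(i)] There is an equivariant Hodge--Tate period map
$z=(z_\sigma):X_\infty\to(\mathbb P^1)^I$, under which equivariant line
bundles pull back to automorphic ones. Let $\cl T_\sigma$ be the pullback
of the tangent bundle of the $\sigma$-th factor. Let $\vartheta_\sigma\in
H^1(X,\cl T_\sigma^{-1})$ be the class of the Hodge--Tate sequence; where
$z_\sigma$ is finite, it is given up to sign by the cocycle
$\mathsf c_\sigma/(\mathsf c_\sigma z_\sigma+\mathsf d_\sigma)$. If $\nu$
is the projection to the \'etale site of $Y$, then
$R^i\nu_*\widehat{\cl O}=\Omega^i_Y$, and the $\vartheta_\sigma$ induce
the Kodaira--Spencer isomorphism \cite[\S\S4--5]{RC}. In particular the
image of $\bigcup_\sigma\vartheta_\sigma$ in $R^d\nu_*$ vanishes nowhere.

\item[(ii)] The sheaf $\cl A=A\widehat\otimes\widehat{\cl O}$ satisfies
$H^d(X,\cl A)=H^d(Y,A)$. This follows from the logarithmic primitive
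comparison theorem \cite{DLLZ}, since the unit ball of $L\langle
u_\sigma\rangle$ modulo any power of $p$ is a union of finite local
systems.

\item[(iii)] The overconvergent cusp forms of the weight corresponding to
$\kappa$ are functions on a neighbourhood of $z^{-1}(\rr_p)$, invariant
for the automorphy factor
\begin{equation}\label{factor}
j_\kappa(\gamma,z)\prod_\sigma
\frac{(\mathsf c_\sigma z_\sigma+\mathsf d_\sigma)^2}{\sigma(\det\gamma)}.
\end{equation}
The Atkin--Lehner involution identifies them, with the transposed Hecke
operators, with the usual overconvergent cusp forms \cite{BHW}. Locally
on weight space, the cusp forms of bounded slope are the fibres of a
finite projective module, and they contain the classical cusp forms of
that slope \cite{AIP}. By the $q$-expansion principle, an eigenform for
all of $\cl H$ is determined by its eigenvalues and its first Fourier
coefficient \cite{Hi}.
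\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop-onesign}]
Let $\cl S$ be the generalized eigenspace of $x_J$ in the overconvergent
cusp forms. By (iii), its socle has dimension at most one. At nearby
large locally algebraic weights, the fibres of the family of symbols
through $x_J$ are classical and cuspidal. Each sign of such a fibre
therefore embeds in the fibre of the family of cusp forms through $x_J$.
Comparing ranks gives
\[\dim\cl S\ge\dim H^\eps\quad\text{for all }\eps.\]
It is now enough to construct a Hecke equivariant injection $\cl S\to
H^d(X,\cl A)$. Indeed, its projection to some $H^\eps$ is then non-zero
on the socle, hence injective, hence bijective.

\emph{Construction.} Let $X'\subset X$ be the open set where all
$|z_\sigma|\le p$. Powers of $U_p$ contract this polydisc into any
neighbourhood of $\rr_p$, so the elements of $\cl S$ extend to $X'$. Let
$\Delta_\sigma$ be the divisor $u_\sigma=z_\sigma$, and form the complex
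of $\cl A$-modules on $X$
\[K=\bigotimes_\sigma\big[\cl A\to\cl A(\Delta_\sigma)\big],\]
in degrees $0,\dots,d$. It is acyclic on the open set where some
$|z_\sigma|\ge p^{1/2}$. This set and $X'$ cover $X$, so
$H^d(X,K)=H^d(X',K)$.

On $X'$, form the complex $K'$ in the same way from the functions on the
polydisc $|u_\sigma|\le p$. The $u_\sigma-z_\sigma$ are coordinates on
that polydisc. So $K'$ has cohomology only in degree $d$, and there it is
the line bundle with automorphy factor \eqref{factor}. Restriction of
functions and projection to degree $0$ give
\[\beta:\cl S\to H^d(X',K')\to H^d(X',K)=H^d(X,K)\to H^d(X,\cl A).\]
This construction commutes with pullback to smaller levels and finer
compactifications. It commutes with the matrices $\gamma$, because they
map each polydisc into itself and preserve the $\Delta_\sigma$. After
pullback to a smaller level, which is injective, a Hecke operator is a
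sum of such maps. Thus $\beta$ is Hecke equivariant.

\emph{Injectivity.} Restrict to the part of $Y$ where all
$|z_\sigma|\le1$, and push $\beta(f)$ forward along evaluation at $u=z$.
The resulting class is computed by the common quotient of $K'$ and $K$
whose $\sigma$-th factor is
\[\cl A/\cl A(-\Delta_\sigma)\longrightarrow
\cl A(\Delta_\sigma)/\cl A(-\Delta_\sigma).\]
So it is the cup product of $f$ with $d$ extension classes. In one
variable,
\[\frac{(\mathsf cu+\mathsf d)^n}{\gamma u-\gamma z}\equiv
\frac{(\mathsf cz+\mathsf d)^{n+2}}{\det\gamma}
\left(\frac1{u-z}+(n+1)\frac{\mathsf c}{\mathsf cz+\mathsf d}\right)
\pmod{u-z}.\]
Hence the $\sigma$-th extension class is
$\pm(n_\sigma(\kappa)+1)\vartheta_\sigma$, and the class we obtain is
\[\pm\prod_\sigma\big(n_\sigma(\kappa)+1\big)\cdot
f\cup\bigcup_\sigma\vartheta_\sigma .\]
By (i), this is non-zero when $f\ne0$.
\end{proof}

\subsection{Comparison of the signs}\label{sec-signs}

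\begin{proposition}\label{prop-signs}
If $x$ has a scalar place, every $M^\eps$ is free of rank one over $T$.
\end{proposition}

\begin{proof}
Let $F'\subset L$ be the Galois closure of $F$. Transporting $\rho$ by
$\sigma\in I$ and restricting gives a representation $\rho^\sigma$ of
$G_{F'}$. Its fibre at $x$ is absolutely irreducible, because $F'$ is
totally real and $\pi$ has regular weight. We shall make
$\bigotimes_\sigma\mathrm M_2(T)$ act on $M$.

Call an arithmetic point $x'\in V$ \emph{general} if its integers
$h_\sigma(x')$ are large and pairwise distinct. Such points are Zariski
dense. They have no complex multiplication. Indeed, at a scalar place $v$
of $x$ the valuation of $U_v$ is constant on $V$, and equals
$\frac12\sum_{\sigma\in I_v}h_\sigma$ if $\varpi_v$ has valuation one.
For a CM form it would be either a partial sum of the $h_\sigma(x')$,
$\sigma\in I_v$, or half of their sum, hence zero or large.

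So each $\rho^\sigma_{x'}$ has Zariski dense image in $\PGL_2$. Their
adjoint representations have different Hodge--Tate weights. By Goursat's
lemma, the image of $G_{F'}$ in $\PGL_2^I$ is Zariski dense. In
particular $r_{x'}=\bigotimes_\sigma\rho_{x'}^\sigma$ is irreducible. By
the theorem of Brylinski and Labesse \cite{BrL} (see also \cite{Ne}), it
is the representation of $G_{F'}$ on the fibre $\W_{x'}$. Also, the
elements $g$ for which $r_{x'}(g)$ has $2^d$ distinct eigenvalues form a
dense open subset of $G_{F'}$.

Choose a general point on each irreducible component of $V$. By
Chebotarev's theorem there is a finite set $\Sigma\subset G_{F'}$ of
geometric Frobenius elements, at primes $q$ as in \S\ref{sec-van}, with
two properties. First, each $g\in\Sigma$ has $2^d$ distinct eigenvalues
at the chosen points, and hence on a Zariski dense set $V_0$ of general
points. Second, for each $\sigma$, four of the matrices
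$\rho_x^\sigma(g)$ form a basis of $\mathrm M_2(L)$. After shrinking, the
corresponding $\rho^\sigma(g)$ form a basis of $\mathrm M_2(\T)$.

The module $\W$ can be computed from a profinite module of distributions
over an open polydisc, as in \cite[\S3]{CHJ}. So the partial Frobenii at
the prime of $g\in\Sigma$ give commuting $\cl O(U)$-linear operators
$\varphi_{g,\sigma}$ on $\W$, with product $g$. They commute with the
Hecke operators prime to $q$. By strong multiplicity one at the classical
fibres, they are $\T$-linear.

Let $x'\in V_0$. Each $\varphi_{g,\sigma}$ preserves the eigenlines of
$g$ in $\W_{x'}$. By \eqref{congruence}, it acts on each line by an
eigenvalue of $\rho^\sigma_{x'}(g)$. The product over $\sigma$ of these
eigenvalues determines each of them. Hence $\varphi_{g,\sigma}$ acts on
$r_{x'}$ as $1\otimes\dots\otimes\rho_{x'}^\sigma(g)\otimes\dots\otimes1$.

Using the chosen bases, define $\T$-linear maps $\mathrm
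M_2(\T)\to\End_\T(\W)$ by $\rho^\sigma(g)\mapsto\varphi_{g,\sigma}$. They
are ring homomorphisms with commuting images, since this can be tested on
$V_0$. Therefore $\mathrm M_{2^d}(T)$ acts on $M$, and $M\simeq
P^{\oplus2^d}$ for some $T$-module $P$.

By Proposition \ref{prop-onesign} and faithfulness, one summand $M^\eps$
is isomorphic to $T$. By the Krull--Schmidt theorem, $T$ is a summand of
$P$. Both are free over $\Lambda$ of the same rank as $M^\eps$, so
$P\simeq T$. Thus $M$ is free over $T$, and so is each $M^\eps$.
\end{proof}

\subsection{The kernel of the specialization map}\label{sec-kernel}

\begin{proposition}\label{prop-kernel}
The kernel of $M\to M^I$ is $(w_\sigma,y_\sigma:\sigma\in I)M$.
\end{proposition}

\begin{proof}
One inclusion is Lemma \ref{lem-matrix}(2). Let $K_\sigma$ be the kernel
of $M\to M^\sigma$. By \eqref{bgg} we have $K_\sigma/w_\sigma M\simeq
M_\sigma/w_\sigma$. By induction on $J$ in \eqref{bgg}, the kernel of
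$M\to M^I$ is $\sum_\sigma K_\sigma$. So it suffices to prove that
$K_\sigma\subseteq(w_\sigma,y_\sigma)M$. We may assume $M_\sigma\ne0$.
Let $\sigma\in I_v$.

\emph{Suppose that $v$ is not scalar.} By Lemma \ref{lem-companion}, the
element $\xi_\sigma\in T$ lies in $\m$, and $\xi_\sigma K_\sigma\subseteq
w_\sigma M$. Then $\eta_\sigma$ is a unit, and
$w_\sigma\eta_\sigma=y_\sigma\xi_\sigma$ by Lemma \ref{lem-matrix}(1). So
$\xi_\sigma$ is injective on $M$, and $\xi_\sigma
K_\sigma\subseteq\xi_\sigma y_\sigma M$. Hence $K_\sigma\subseteq
y_\sigma M$.

\emph{Suppose that $v$ is scalar.} Choose $\tau$ as in Lemma
\ref{lem-companion}(3). Let $\fa_\sigma,\fa_\tau\subset T$ be the
annihilators of $M^\sigma,M^\tau$. By Lemma \ref{lem-families}, they are
also the annihilators of each sign separately. By Proposition
\ref{prop-signs}, $K_\sigma=\fa_\sigma M$, and each sign of $M^\tau$ is
isomorphic to $T/\fa_\tau$. Each sign of $M_\sigma/w_\sigma$ is
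isomorphic to
\[C=\fa_\sigma/(w_\sigma).\]
So $C$ is cyclic, by Proposition \ref{prop-onesign}, and $w_\tau$ is
injective on it.

Since $M_{\{\sigma,\tau\}}=0$, the sequence \eqref{bgg} gives
$M_\sigma/w_\tau=M_\sigma^\tau$. It also gives an injection of
$M^\tau_\sigma/w_\sigma$ into $M^\tau/w_\sigma$. Therefore
\begin{equation}\label{killed}
\fa_\tau C\subseteq w_\tau C.
\end{equation}

In the basis $\xi_\sigma,\xi_\tau$, write
\[c_\sigma=y\xi_\sigma-w\xi_\tau,\qquad c_\tau=y'\xi_\tau-w'\xi_\sigma.\]
Then $w$ and $w'$ are unit multiples of $w_\sigma$ and $w_\tau$, and
$(w,y)=(w_\sigma,y_\sigma)$, $(w',y')=(w_\tau,y_\tau)$. By Lemma
\ref{lem-matrix}, we have
\[yy'=ww',\qquad y\in\fa_\sigma,\qquad y'\in\fa_\tau.\]
The surjection of Lemma \ref{lem-companion}(2) kills $\xi_\sigma$ and
$c_\tau$, so it sends $\xi_\tau$ to a unit, and $y'C=0$.

Let $b\in\fa_\sigma$ generate $C$. Then $y'b=wg$ for some $g\in T$. As
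$w$ is injective on $T/\fa_\tau$, we have $g\in\fa_\tau$. Multiplying by
$y$ and cancelling $w$ gives $w'b=gy$. Write $y=ub$ in $C$, with $u\in
T$. By \eqref{killed},
\[w'C=ugC\subseteq uw'C.\]
Since $w'C\ne0$, Nakayama's lemma shows that $u$ is a unit. Thus $y$
generates $C$, and $\fa_\sigma=(w_\sigma,y_\sigma)$.
\end{proof}

\subsection{Proof of the Control Theorem}\label{sec-proof}

We recall some facts from \cite[\S A2.6]{Ei}. Let $\Theta$ be an
$m\times(n+m)$ matrix, with $n\geq1$. Its Eagon--Northcott complex
$\EN(\Theta)$ is a free complex of length $n+1$, whose $H_0$ is the
quotient by the maximal minors. It is exact wherever $\Theta$ is
surjective, and it is a resolution when the ideal of maximal minors has
grade $n+1$. The top cohomology of its dual is $\Sym^n\coker\Theta$. We
write $\Kos$ for a Koszul complex.

\begin{lemma}\label{lem-EN}
Let $R$ be a local $L$-algebra and $m\in\{1,2\}$. Let
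$\Theta=(y_1\zeta_1,\dots,y_n\zeta_n\mid B)$, where $\zeta_i\in R^m$, and
the $y_i$ and the entries of the $m\times m$ matrix $B$ are non-units. If
$m=2$, assume that the $\zeta_i$ are unimodular. Then there is a map of
complexes
\[\EN(\Theta)\to\Kos(y_1,\dots,y_n,\det B),\]
equal to the identity in degree $0$, whose dual induces a map $R/(y_i,\det
B)\to\Sym^n\coker\Theta$ sending $1$ to a unit times
$\zeta_1\cdots\zeta_n$.
\end{lemma}

\begin{proof}
If $m=1$, both are Koszul complexes and the map is the evident one.

If $m=2$, we may take for $R$ a localization of the polynomial ring in
the $y_i$ and the entries of the $\zeta_i$ and of $B$. On the stratum
where exactly $k$ of the $y_i$ vanish, the rank of $\Theta$ drops in
codimension $n-k+1$. So the maximal minors have codimension $n+1$, and
both complexes are resolutions. Take any comparison map. By duality, it
identifies $R/(y_i,\det B)$ with the submodule of $\Sym^n\coker\Theta$
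killed by the $y_i$ and by $\det B$. The element $\zeta_1\cdots\zeta_n$
belongs to this cyclic submodule. It is non-zero in the closed fibre of
$\Sym^n\coker\Theta$, so it generates the submodule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{control}]
By Proposition \ref{prop-kernel} and \eqref{classical}, the module
$M^\eps/(w,y)$ is cyclic, where $(w,y)$ now denotes the ideal generated
by all $w_\sigma,y_\sigma$. So $M^\eps$ is cyclic. Being faithful, it is
free of rank one, which is part 1. It follows that $T$ is finite free
over $\Lambda$ and that $T/(w,y)=\Tcl$.

In particular $T=S/\mathfrak k$ for an ideal $\mathfrak k$, and $T$ is
Cohen--Macaulay of codimension $c=d+\#\{v\mid p\}$ in $S$. Its dualizing
module is
\[\omega=\Hom_\Lambda(T,\Lambda)\simeq\Ext^c_S(T,S).\]

\emph{Step 1: lifting the matrices.} The kernel of $S\to\Tcl$ is
$\mathfrak j=(w,y,a_v^{e_v})$. Lift $\xi_\sigma$ and $\eta_\sigma$ to
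$S$, and define $c_\sigma$ by the same formula as before.

If $v$ is not scalar, then $B_v=0$ in $T$. We lift it to an element of
$\mathfrak k$ congruent to $a_v^{e_v}$ modulo $(w,y)$, which is possible
because $T/(w,y)=\Tcl$. If $v$ is scalar, take any lift. By Lemma
\ref{lem-matrix}(2), $\det B_v$ is then a unit times $a_v^2$ modulo
$\m_S\mathfrak j$. By Nakayama's lemma,
\begin{equation}\label{ideal}
\mathfrak j=(w_\sigma,y_\sigma,\det B_v).
\end{equation}
Let $\mathfrak d\subseteq\mathfrak k$ be the ideal generated by the
maximal minors of all the lifted $\Theta_v$. Put
\[E=\bigotimes_v\EN(\Theta_v),\qquad
\cl N=H^c(E^\vee)=\bigotimes_v\Sym^{d_v}\coker\Theta_v.\]
The complex $E$ has length $c$, and $H_0(E)=S/\mathfrak d$. Lift
$S/\mathfrak d\to T$ to a map from $E$ to a minimal free resolution $G$
of $T$. Dualizing gives a map $\psi:\omega\to\cl N$.

\emph{Step 2: $\psi$ is surjective.} For $s=(s_\sigma)\in L^I$, put
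$S_s=S/(w_\sigma-s_\sigma y_\sigma)$. The elements $w_\sigma-s_\sigma
y_\sigma$ form a system of parameters of $T$ for $s=0$, and hence for all
$s$ in a Zariski open neighbourhood of $0$. For such $s$ they form a
regular sequence, so $G\otimes S_s$ resolves $T\otimes S_s$. By
\eqref{ideal}, $\Kos(y_\sigma,\det B_v)$ resolves $\Tcl$ over $S_s$. We
obtain maps
\[E\otimes S_s\to G\otimes S_s\to\Kos(y_\sigma,\det B_v),\]
and dually
\begin{equation}\label{composite}
\Ext^c_{S_s}(\Tcl,S_s)\to\omega\otimes S_s\xrightarrow{\ \psi\ }\cl N\otimes S_s.
\end{equation}
Over $S_s$ we have $c_\sigma=y_\sigma(\xi_\sigma-s_\sigma\eta_\sigma)$.
Since the Koszul complex is a resolution, the composite map of complexes
is homotopic to the tensor product of the maps of Lemma \ref{lem-EN}. So
\eqref{composite} sends a generator to a unit times
\begin{equation}\label{product}
\bigotimes_v\prod_{\sigma\in I_v}(\xi_\sigma-s_\sigma\eta_\sigma).
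\end{equation}
A linear form on $\cl N/\m_S\cl N=\bigotimes_v\Sym^{d_v}N_v^\vee$ which
kills \eqref{product} for a Zariski dense set of $s$ kills every product
containing one of $\xi_\sigma,\eta_\sigma$ for each $\sigma$. These
products span, because each pair $\xi_\sigma,\eta_\sigma$ spans
$N_v^\vee$. So $\psi$ is surjective modulo $\m_S$, and hence surjective.

\emph{Step 3: conclusion.} The support of $\cl N$ is the zero set of
$\mathfrak d$. By Step 2 it is contained in that of $\mathfrak k$, so
$\mathfrak d$ has grade $c$. The complex $E$ has length $c$ and is exact
outside this set. By the acyclicity lemma it is a resolution. Thus
$S/\mathfrak d$ is Cohen--Macaulay with dualizing module $\cl N$. In
particular $\cl N$ has annihilator $\mathfrak d$. It is killed by
$\mathfrak k$, being a quotient of $\omega$. So $\mathfrak d=\mathfrak
k$, and $\psi$ is an isomorphism. This proves part 4 and the existence in
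part 2. Uniqueness holds because $\End_T(\omega)=T$.

Finally, $\omega/\m_\Lambda\omega$ is the dual of
$M^\eps/\m_\Lambda=H^d_c(Y,D_\lambda)_x^\eps$, so $\omega/\m\omega$ is
the dual of the eigenspace. For $s=0$, local duality identifies the first
arrow of \eqref{composite} with the transpose of $\spe:T/\m_\Lambda
T\to\Tcl$. A generator of the dual of $\Tcl$ is a linear form which does
not vanish on the socle $L\Psi_x^\eps$. Formula \eqref{product} with
$s=0$ now gives part 3.
\end{proof}

Theorem \ref{thA} follows from Proposition \ref{prop-van} and Theorem
\ref{control}, because in characteristic zero $\Sym^{d_v}N_v^\vee$ is
dual to $\Sym^{d_v}N_v$.

\begin{proof}[Proof of Corollary \ref{corC}]
We have seen that $T$ is Cohen--Macaulay. Its type is
$\dim\omega/\m\omega=\prod_{v\ \mathrm{scalar}}(1+d_v)$, which is one
exactly when there is no scalar place. If all $e_v=1$, no place is
scalar, and $T$ is cut out in $S$ by the $c_\sigma$ and the $B_v$. The
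linear part of $c_\sigma$ is a non-zero form in $y_\sigma,w_\sigma$, and
$B_v\equiv a_v$ modulo $(w,y)$. These linear parts are independent, so
$T$ is regular.
\end{proof}

\section{$p$-adic $L$-functions}

\subsection{Special values of classical modular symbols}\label{sec-classical}

For every weight $\kappa$ with values in an affinoid algebra $R$,
Bergdall and Hansen \cite[\S7]{BH} construct an $R$-linear period map
\[\cl P_\kappa:H^d_c(Y,D_\kappa)\to R\,\widehat\otimes\,\cl O(\cl X(\Gamma)),\]
compatible with base change. No hypothesis is needed for this. The value
$\cl P_\kappa(\Phi)(\chi)$ is obtained by restricting $\Phi$ to the cycle
of the diagonal torus and pairing it with the function
$\kappa_2^{-1}\chi$ on $\rr_p^\times$, extended by zero.

Suppose that $\lambda_2(u)=\prod u_\sigma^{b_\sigma}$ near $1$. A
character of $\Gamma$ is \emph{critical} if it has the form
$\chi=\theta\chi_\cyc^j$, with $\theta$ of finite order and $j$ an
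integer such that $b_\sigma\le j\le b_\sigma+n_\sigma$ for all $\sigma$.
The above function then lies in $A^I_\lambda$. So the value at $\chi$
depends only on the classical specialization, and we write
\begin{equation}\label{value}
\cl P_\lambda(\Phi)(\chi)=L(\spe(\Phi),\chi).
\end{equation}

The number $L(\Psi_x^\eps,\chi)$ is a Hecke integral of the refined
newform. If $\lambda$ is algebraic and $\chi$ has sign $\eps$, then by
\cite[\S\S4, 7]{BH}
\[L(\Psi_x^\eps,\theta\chi_\cyc^j)=
\prod_{v\mid p}\cl E_v(\alpha,\theta,j)\cdot\Lambda^{\mathrm{alg}}(\pi\otimes\theta,j+1).\]
Here $\Lambda^{\mathrm{alg}}$ is the completed $L$-value divided by the
period and the Gauss sum, normalized as in \cite[\S1.1]{BH}, and $\cl
E_v$ is the usual interpolation factor. For example, if $\theta$ has
conductor exponent $f_v>0$ at $v$, then $\cl
E_v=(Nv^{\,j+1}/\alpha_v(\varpi_v))^{f_v}$. This computation concerns
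only classical forms and does not use decency. For the local factors in
the presence of a nebentypus at $p$, see \cite[\S4]{BDJ}.

\subsection{The $p$-adic $L$-function of a family}

\begin{proof}[Proof of Theorem \ref{thB}]
Finite modules over a noetherian local ring are isomorphic if their
completions are. So by Theorem \ref{control}, after shrinking $V$, there
is an isomorphism of $\T$-modules
\begin{equation}\label{spread}
\Hom_{\cl O(U)}(\W^\eps,\cl O(U))\simeq\bigotimes_v\Sym^{d_v}\cl Q_v.
\end{equation}
We may also assume that the endomorphism ring of this module is $\T$, so
that \eqref{spread} is unique up to $\T^\times$.

Let $\widetilde V$ be the fibre product over $V$ of the spaces $\mathbb
P(\cl Q_v)$ of invertible quotients of $\cl Q_v$. Let $\cl L_v$ be the
universal quotient, and put $\cl L=\bigotimes_v\cl L_v^{d_v}$. The fibre
of $\cl Q_v$ at an arithmetic point $x'$ is the dual of $N_v(x')$. So the
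points of $\widetilde V$ above $x'$ are its triangulations, and the
vectors $\ell_v$ trivialize the fibres of the $\cl L_v$. If $v$ is not
scalar for $x$, then $\cl Q_v$ is free of rank one near $x$, by Lemma
\ref{lem-matrix}(1). This gives the last sentence of the theorem.

The right side of \eqref{spread}, pulled back to $\widetilde V$, maps
onto $\cl L$. This map is the same as a section
\[\Phi\in H^0\big(\widetilde V,\W^\eps\otimes_{\cl O(U)}\cl L\big).\]
It is an eigensymbol because the map is $\T$-linear, and it vanishes
nowhere because the map is surjective. Define
\[L_p^\eps=(\cl P_U\otimes1)(\Phi).\]

Let $x'\in V$ be arithmetic. The completion of \eqref{spread} at $x'$
agrees, up to a unit, with the isomorphism of Theorem \ref{control} for
$x'$. So the value of $\Phi$ at $(x',\ell)$ is the symbol $\Phi_\ell$ of
Theorem \ref{thA}, times a non-zero constant independent of $\ell$. Its
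classical specialization is therefore $\Omega(x')\xi(\ell)\Psi_{x'}^\eps$
with $\Omega(x')\ne0$. The interpolation formula follows from
\eqref{value}.
\end{proof}

\begin{rem}\label{rem-necessary}
The control theorem of \cite{BL} produces an eigensymbol with
coefficients in the local Hecke algebra itself. Here such a symbol is an
element of $\Hom_T(\omega,T)\subseteq M^\eps\otimes_\Lambda T$. If it is
non-zero at $x$, it is a surjection $\omega\to T$ between free
$\Lambda$-modules of the same rank, and then $T$ is Gorenstein. So when
$x$ has a scalar place, every eigensymbol over $V$ vanishes at $x$.
\end{rem}

\subsection{Relations with earlier $p$-adic $L$-functions}

\begin{coro}
\begin{enumerate}
\item If $x$ is decent in the sense of \cite{BH}, it has a single
triangulation $\ell$, and $L_p^\eps(x,\ell,\cdot)$ is the $p$-adic
$L$-function of \cite{BH} up to a non-zero constant.
\item If $x$ is nearly ordinary, then $T=\Lambda$ and $L_p^\eps$ is a
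function on $U\times\cl X(\Gamma)$. The factor $\Omega(x')\xi(\ell)$ is
non-zero at every arithmetic point $x'\in V$.
\item If every place above $p$ is scalar for $x$, then $\Psi_x^\eps$
lifts to an overconvergent eigensymbol, but not uniquely. For every
$\ell$ avoiding the Hodge lines, $L_p^\eps(x,\ell,\cdot)$ interpolates
all the values $L(\Psi_x^\eps,\chi)$ with a non-zero constant.
\end{enumerate}
\end{coro}

\begin{proof}
At a decent point, Bergdall and Hansen show that the eigenspace is a
line, and define their function by applying $\cl P_\lambda$ to a
generator. By Theorem \ref{thA}, no place is then scalar and $\Phi_\ell$
is such a generator. This proves part 1.

If $x$ is nearly ordinary, then all $e_v=1$. The companions $x_J$ with
$J\ne\emptyset$ have negative slope, so they do not occur. By
\eqref{bgg}, $\spe$ is bijective on the localization at $x$, and
$T/\m_\Lambda T=\Tcl=L$. Hence $T=\Lambda$, and $\xi(\ell)\ne0$ by
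Theorem \ref{thA}(3). The same applies to the other arithmetic points of
$V$, which are also nearly ordinary. This proves part 2.

Part 3 follows from Theorems \ref{thA} and \ref{thB}, because at a scalar
place each $\xi_\sigma$ is a non-zero linear form on a plane.
\end{proof}

\begin{thebibliography}{DLLZ}

\bibitem[AIP]{AIP} F. Andreatta, A. Iovita, V. Pilloni, \emph{On
overconvergent Hilbert modular cusp forms}, Ast\'erisque 382 (2016); and
\emph{The adic, cuspidal, Hilbert eigenvarieties}, Res. Math. Sci. 3
(2016).

\bibitem[BL]{BL} B. Balasubramanyam, M. Longo, \emph{$\Lambda$-adic
modular symbols and several variable $p$-adic $L$-functions over totally
real fields}, arXiv preprint (2007).

\bibitem[BDJ]{BDJ} D. Barrera, M. Dimitrov, A. Jorza, \emph{$p$-adic
$L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J.
Eur. Math. Soc. 24 (2022).

\bibitem[Be]{Be} J. Bella\"iche, \emph{Critical $p$-adic $L$-functions},
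Invent. Math. 189 (2012).

\bibitem[BH]{BH} J. Bergdall, D. Hansen, \emph{On $p$-adic $L$-functions
for Hilbert modular forms}, Mem. Amer. Math. Soc. (2024),
arXiv:1710.05324.

\bibitem[BMP]{BMP} A. Betina, A. Maksoud, A. Pozzi, \emph{The eigencurve
at crystalline points with scalar Frobenius and Gross--Stark regulators},
arXiv:2502.00876.

\bibitem[BW]{BW} A. Betina, C. Williams, \emph{Arithmetic of
$p$-irregular modular forms: families and $p$-adic $L$-functions},
arXiv:2011.02331.

\bibitem[BHW]{BHW} C. Birkbeck, B. Heuer, C. Williams,
\emph{Overconvergent Hilbert modular forms via perfectoid modular
varieties}, Ann. Inst. Fourier 73 (2023).

\bibitem[BHS]{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{A local
model for the trianguline variety and applications}, Publ. Math. IH\'ES
130 (2019).

\bibitem[BrL]{BrL} J.-L. Brylinski, J.-P. Labesse, \emph{Cohomologie
d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura},
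Ann. Sci. \'Ec. Norm. Sup\'er. 17 (1984).

\bibitem[CT]{CT} A. Caraiani, M. Tamiozzo, \emph{On the \'etale
cohomology of Hilbert modular varieties with torsion coefficients},
Compos. Math. 159 (2023).

\bibitem[CHJ]{CHJ} P. Chojecki, D. Hansen, C. Johansson,
\emph{Overconvergent modular forms and perfectoid Shimura curves}, Doc.
Math. 22 (2017).

\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu,
\emph{Logarithmic adic spaces: some foundational results}, in $p$-adic
Hodge Theory, Singular Varieties, and Non-Abelian Aspects, Springer
(2023).

\bibitem[Di]{Di} M. Dimitrov, \emph{Automorphic symbols, $p$-adic
$L$-functions and ordinary cohomology of Hilbert modular varieties},
Amer. J. Math. 135 (2013).

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative algebra with a view
toward algebraic geometry}, Springer (1995).

\bibitem[HHS]{HHS} E. Hellmann, V. Hernandez, B. Schraen, \emph{Patching
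and multiplicities of $p$-adic eigenforms}, preprint (2024).

\bibitem[Hi]{Hi} H. Hida, \emph{On $p$-adic $L$-functions of
$GL(2)\times GL(2)$ over totally real fields}, Ann. Inst. Fourier 41
(1991).

\bibitem[Ho]{Ho} S. Howe, \emph{Overconvergent modular forms are
highest-weight vectors in the Hodge--Tate weight zero part of completed
cohomology}, Forum Math. Sigma 9 (2021).

\bibitem[Ji]{Ji} Y. Jiang, \emph{Classicality for Hilbert modular forms},
arXiv:2605.18426.

\bibitem[JP]{JP} Y. Jiang, L. Pan, \emph{Plectic Lie algebra action on
Hilbert modular varieties}, arXiv:2609.34465.

\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of
arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc.
27 (2014).

\bibitem[Li]{Li} R. Liu, \emph{Cohomology and duality for
$(\varphi,\Gamma)$-modules over the Robba ring}, Int. Math. Res. Not.
(2008).

\bibitem[Mo]{Mo} S. Molina Blanco, \emph{Extremal $p$-adic
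$L$-functions}, arXiv:2007.09984.

\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and
semisimplicity of \'etale cohomology of quaternionic Shimura varieties},
Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of
automorphic Galois representations of unitary type}, J. Eur. Math. Soc.
25 (2023).

\bibitem[Oc]{Oc} T. Ochiai, \emph{Several variables $p$-adic
$L$-functions for Hida families of Hilbert modular forms}, Doc. Math. 17
(2012).

\bibitem[Pa]{Pa} L. Pan, \emph{On locally analytic vectors of the
completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic
completed cohomology}, arXiv:2209.01057.

\bibitem[Sk]{Sk} C. Skinner, \emph{A note on the $p$-adic Galois
representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).

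\bibitem[TX]{TX} Y. Tian, L. Xiao, \emph{$p$-adic cohomology and
classicality of overconvergent Hilbert modular forms}, Ast\'erisque 382
(2016).

\end{thebibliography}

\end{document}
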